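# Holomorphy of the complete twisted symmetric and exterior square L-functions of GL(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all poles of the complete L-functions $L(s,\Pi,\mathrm{Sym}^2\otimes\chi)$ and $L(s,\Pi,\wedge^2\otimes\chi)$, for every cuspidal representation $\Pi$ of $\mathrm{GL}_n$ over a number field and every Hecke character $\chi$. We do so by showing that the Langlands factor at the bad places is the greatest common divisor of a family of zeta integrals. The main tool is a recurrence on an open orbit, alternated with the functional equation, as in work of Li, Liu, Su and Sun on Rankin–Selberg convolutions.

## 1. Introduction

Let $k$ be a number field with adele ring $\mathbb A$. Let $\Pi$ be a unitary cuspidal representation of $\mathrm{GL}_n(\mathbb A)$, $n\ge2$, with local parameters $\phi_v$, and let $\chi$ be a unitary Hecke character. For $r=\mathrm{Sym}^2$ or $\wedge^2$ put
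$$L(s,\Pi,r\otimes\chi)=\prod_{\text{all }v}L\big(s,(r\circ\phi_v)\otimes\chi_v\big).$$
We prove Langlands' conjecture on the holomorphy of these functions.

**Theorem A.** *Both functions are entire unless $\Pi^\vee\cong\Pi\otimes\chi|\cdot|^{it}$ for some real $t$. If $\Pi^\vee\cong\Pi\otimes\chi$, then one of them is entire, and the other is holomorphic except for simple poles at $s=0$ and $s=1$.*

### Previous results

Meromorphic continuation and the functional equation are due to Shahidi [Sh1]. The case $n=2$ is due to Gelbart and Jacquet [GJ].

- **Partial L-functions.** With the archimedean and ramified factors removed, holomorphy was proved for $\mathrm{Sym}^2$ by Bump–Ginzburg [BG] and Takeda [T1, T2]. For $\wedge^2$ it was proved by Belt [Be], building on [JS]. Miller and Schmid [MS] restored the archimedean factor for $\wedge^2$ over $\mathbb Q$.
- **Complete L-functions.** Kim's method [Ki] treats $\Pi$ that are not essentially self-dual. Grbac [Gr] deduced the case $\chi=1$ from Arthur's endoscopic classification, whose last missing ingredient is the subject of the recent preprint [HD]. Twisting $\Pi$ then covers every $\chi$ that is a square.
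- **Local theory for $\wedge^2$.** Archimedean functional equations were proved in [JLST, JLS]. Jo and Yadav [JY], using [Jo1], wrote the complete untwisted $L(s,\Pi,\wedge^2)$ as a finite sum of global integrals.
- **Local theory for $\mathrm{Sym}^2$.** At finite places, the greatest common divisor was identified for square-integrable representations [Y] and for $n=2$ [Jo2].

### What is new

To our knowledge, apart from low-rank cases, Theorem A was open when $n$ is even, $\Pi^\vee\cong\Pi\otimes\chi$, and $\chi$ is not a square. Grbac's argument would require an endoscopic classification for general spin groups there. Our proof covers all cases and uses no endoscopy.

Theorem B in §3 gives the functional equation and the greatest common divisor at the bad places, for all generic representations. For $\mathrm{Sym}^2$ it is new even when $\chi=1$.

### Method

Since the Ramanujan conjecture is unknown, a bad local factor at $s$ and its dual at $1-s$ may have poles at the same point of the critical strip. Holomorphy of the partial L-function and the functional equation therefore do not suffice. We must show that the zeta integrals attain every pole of the bad factors, with full multiplicity.

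Li, Liu, Su and Sun [LLSS] study Rankin–Selberg integrals in the induced model, on an open orbit in a product of flag varieties and $F^n$. They remove the dominant inducing character by a recurrence, apply the functional equation, and repeat. We follow this scheme. Our recurrence (§5) applies to cuspidal blocks of any size and needs almost nothing about the kernel of the integral. This lets us apply it to metaplectic theta functions.

We also borrow three other ideas.

- The choice between the largest and smallest exponent in §6 goes back to [JPSS] and [J, §12], and is also used in [JY].
- The use of a dense set of globalizable representations in §4 is due to Beuzart-Plessis [BP].
- The integral in §8 is a variant of those in [BG, T1], with the Eisenstein series replaced by a theta function on $\mathrm{GL}_{n+1}$.

## 2. Notation and quoted results

Write $G_m=\mathrm{GL}_m$, embedded in the upper left corner of $G_{m+1}$, and $G=G_n$. Let $B_m=T_mN_m$ be the upper Borel subgroup, with modulus character $\delta_m$. Let $P_m$ be the stabilizer of $e_m=(0,\dots,0,1)$, with unipotent radical $U_m$. Let $K$ denote the standard maximal compact subgroup, and put $g^\iota={}^tg^{-1}$ and $[R]=R(k)\backslash R(\mathbb A)$. For $a\in T_n$ put $y_i=a_i/a_{i+1}$ for $i<n$, and $y_n=a_n$.

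Fix a nontrivial character $\psi$ of $k\backslash\mathbb A$, and put $\psi(u)=\psi(\sum u_{i,i+1})$ on $N_n$. For a $\psi$-Whittaker function $W$ put $W^\iota(g)=W(w_0g^\iota)$, where $w_0$ is antidiagonal with alternating entries $\pm1$. This is again a $\psi$-Whittaker function.

A *datum* over $k_v$ is a sequence $\sigma=(\sigma_1,\dots,\sigma_l)$ of irreducible essentially square-integrable representations of groups $G_{n_i}(k_v)$, with $\sum n_i=n$. We call the $\sigma_i$ *blocks*. The exponent $e(\sigma_i)\in\mathbb R$ is defined by requiring $\sigma_i|\det|^{-e(\sigma_i)}$ to be unitary.

Let $I(\sigma)$ be the smooth normalized induction from the *lower* parabolic subgroup. Put $\sigma_\lambda=(\sigma_i|\det|^{\lambda_i})_i$ and $\sigma^\vee=(\sigma_l^\vee,\dots,\sigma_1^\vee)$. All the $I(\sigma_\lambda)$ are realized on one space $V$ of functions on $K$.

A block is *cuspidal* if it is supercuspidal ($v$ finite) or a character ($v$ infinite). A datum is *unlinked* if $\sigma_i\times\sigma_j$ is irreducible for all $i\neq j$.

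**(Q1)** [BP, §§2.5–2.7] The Whittaker functionals on $I(\sigma_\lambda)$ form a line, spanned by the Jacquet integral. The resulting functions $W_{f,\lambda}$, $f\in V$, are entire in $\lambda$. Suppose $\lambda$ lies in a compact set on which all exponents exceed $e$. Then there is $C$, and for each $R$ a continuous seminorm $p$, such that
$$|W_{f,\lambda}(a\kappa)|\le p(f)\,\delta_n^{1/2}(a)|\det a|^{e}(1+|y_n|)^C\prod_{i<n}(1+|y_i|)^{-R}\qquad(a\in T_n,\ \kappa\in K).$$
We write $\mathcal W(\sigma)$ for the space of Whittaker functions of $I(\sigma)$. Then $\mathcal W(\sigma)^\iota=\mathcal W(\sigma^\vee)$.

**(Q2)** (Casselman, Jacquet, Speh, Vogan, Zelevinsky.) Every irreducible generic representation is $I(\sigma)$ for some unlinked $\sigma$. Every block is a quotient of a representation induced from cuspidal blocks. For $t$ outside a countable set, $\sigma_1\times\sigma_2|\det|^t$ is irreducible. The factors of an irreducible product may be interchanged.

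For a finite set $S$ of places containing the archimedean ones, a datum over $k_S=\prod_{v\in S}k_v$ consists of a datum at each $v\in S$. Then $V$ and $\mathcal W(\sigma)$ denote algebraic tensor products, and $\lambda\in\mathbb C^N$, where $N$ is the total number of blocks. The smallest and largest exponents are denoted $e_{\min}$ and $e_{\max}$.

**(Q3)** Let $\sigma$ have unitary blocks and let $w\notin S$. For a dense set of $\lambda\in i\mathbb R^N$, we have $I(\sigma_\lambda)\cong\Pi_S$ for some unitary cuspidal $\Pi$ unramified outside $S\cup\{w\}$. This follows from the limit multiplicity theorem of [FLM] for the levels $\mathfrak p_w^j$, after twisting by $|\det|^{it}$, because residual representations have no tempered components. Compare [BP, §3.7].

**(Q4)** $L(s,\Pi,r\otimes\chi)$ is meromorphic and equals $Ae^{Bs}L(1-s,\Pi^\vee,r\otimes\chi^{-1})$ for constants $A\ne0$ and $B$ [Sh1]. Shahidi's local factors agree with those above by [He, She]. The function has no zero on $\operatorname{Re}s=1$ [Sh2].

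## 3. The zeta integrals

We treat two cases together.

- **Symmetric case.** Put $H=G$ and $\mathcal L(s,\pi)=L(s,\pi,\mathrm{Sym}^2\otimes\chi)$.
- **Exterior case.** Let $H$ be the centralizer of $\mathrm{diag}(1,-1,1,\dots)$. Fix $\tau\in\mathbb R$ and put $\mathcal L(s,\pi)=L(s,\pi,\wedge^2\otimes\chi)\,L(\frac s2+\frac14+i\tau,\pi)$.

Define $\mathcal L^\iota$ by replacing $(\chi,\tau)$ with $(\chi^{-1},-\tau)$. Let $\delta_H$ be the modulus character of $B_n\cap H$.

For a datum over $k_S$ put
$$\mathcal L(s,\sigma)=\prod_{v\in S}\ \prod_i\mathcal L(s,\sigma_{v,i})\prod_{i<j}L(s,\sigma_{v,i}\times\sigma_{v,j}\otimes\chi_v).$$
The reciprocal of each factor is entire in $s$ and in the twisting parameters. The factor indexed by $(v,i,j)$, where $i\le j$, has poles only when
$$\operatorname{Re}s+e(\sigma_{v,i})+e(\sigma_{v,j})\le0.\tag{3.1}$$

For a function $\xi$ on $H(k_S)$ that is left $(N_n\cap H,\psi^{-1})$-equivariant, put
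$$Z(s,W,\xi)=\int_{(N_n\cap H)(k_S)\backslash H(k_S)}W(h)\,\xi(h)\,|\det h|^{s/2}\,dh.$$

**Proposition 3.1.** *For every sufficiently large $S$ there is a vector space $X_S$, each element $\xi$ of which determines linearly two smooth equivariant functions $\xi(h)$ and $\xi^\iota(h)$, with the following properties. The first two hold for both families of functions.*

**(Z1)** *For $a\in T_n(k_S)$, $\kappa\in K\cap H(k_S)$ and every $R$,*
$$|\xi(a\kappa)|\ll\delta_H(a)\delta_n^{-1/2}(a)\prod_{v\in S}\Big((1+|y_{n,v}|)^{-R}\prod_{i<n}(1+|y_{i,v}|)\Big).$$

**(Z2)** *Some $\xi$ has $\xi(1)\ne0$. For each $v\in S$, the functions $(\phi\xi)(h)=\phi(e_nh_v)\xi(h)$, with $\phi\in\mathcal S(k_v^n)$, belong to the family and span it.*

**(Z3)** *For $w\notin S$ we have $X_{S\cup\{w\}}=X_S\otimes X_w$, and both functions attached to a pure tensor factor accordingly.*

**(Z4)** *Let $\Pi$ be unitary cuspidal and unramified outside $S$, and let $W\in\mathcal W(\Pi_S)$. Then*
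$$\mathcal I(s)=Z(s,W,\xi)\,\mathcal L^S(s,\Pi),\qquad \mathcal I^\iota(s)=Z(s,W^\iota,\xi^\iota)\,\mathcal L^{\iota,S}(s,\Pi^\vee)$$
*continue meromorphically, and $\mathcal I(s)=\mathcal I^\iota(1-s)$. The poles of $\mathcal I$ lie on the lines $\operatorname{Re}s=0,1$, except in the exterior case with $n$ odd. In that case they lie among two points $c_1-2i\tau/n$ and $c_2-2i\tau/n$, where $c_1,c_2$ depend only on $\Pi$ and $\chi$.*

This is proved in §§7–8. Sections 4–6 use only (Z1)–(Z4), and prove the following.

**Theorem B.** *Let $\sigma$ be a datum over $k_S$, let $W\in\mathcal W(\sigma)$, and let $\xi\in X_S$.*

*(a) The quotients $Z(s,W,\xi)/\mathcal L(s,\sigma)$ and $Z(s,W^\iota,\xi^\iota)/\mathcal L^\iota(s,\sigma^\vee)$ are entire. For the family $W_{f,\lambda}\in\mathcal W(\sigma_\lambda)$ they are entire in $(s,\lambda)$.*

*(b) There are constants $A\neq0$ and $B$, independent of $W$ and $\xi$, such that*
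$$\frac{Z(1-s,W^\iota,\xi^\iota)}{\mathcal L^\iota(1-s,\sigma^\vee)}=Ae^{Bs}\,\frac{Z(s,W,\xi)}{\mathcal L(s,\sigma)}.$$

*(c) If $\sigma$ is unlinked, the functions $Z(s,W,\xi)/\mathcal L(s,\sigma)$ have no common zero.*

## 4. Continuation and functional equation

**Lemma 4.1.** *The integral $Z(s,W_{f,\lambda},\xi)$ converges absolutely and locally uniformly when $\operatorname{Re}s+2e_{\min}(\sigma_\lambda)>0$. At each such point it is nonzero for some $f$ and $\xi$.*

*Proof.* Use the Iwasawa decomposition, (Q1) and (Z1). The integral is dominated by a product of integrals
$$\int_{k_v^\times}|y|^{i(\operatorname{Re}s/2+e)}(1+|y|)^{-R}\,d^\times y\qquad(1\le i\le n),$$
with $e$ slightly less than $e_{\min}$. These converge.

Put $H_j=H\cap G_j$. Let $\nu_j$ be the positive character of $H_j$ that equals $\delta_{H_j}/\delta_H$ on $T_j$, and define
$$J_j(W,\xi)=\int_{(N_j\cap H)\backslash H_j}W\,\xi\,|\det|^{s/2}\nu_j\,dh.$$
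These integrals converge by the same estimate. Moreover $J_j$ is an integral over $(P_j\cap H)\backslash H_j\cong e_jH_j$ of a continuous inner integral, whose value at the identity is $J_{j-1}$.

The integrand of $J_j$ may be multiplied by $\phi(e_jh)$ for any factorizable Schwartz function $\phi$. For $j=n$ this is (Z2). For $j<n$ it is achieved by averaging right translates of $W$ over $U_{j+1}$. So if $J_j$ vanishes for all $W$ and $\xi$, then so does $J_{j-1}$. But $J_0=W(1)\xi(1)$ is not always zero. ∎

*Proof of Theorem B(a), (b).* Take $\sigma$ with unitary blocks and consider all its twists. For $d=f\otimes\xi$, and by linearity for $d\in V\otimes X_S$, put
$$u_d(s,\lambda)=\frac{Z(s,W_{f,\lambda},\xi)}{\mathcal L(s,\sigma_\lambda)},\qquad v_d(s,\lambda)=\frac{Z(1-s,W^\iota_{f,\lambda},\xi^\iota)}{\mathcal L^\iota(1-s,(\sigma_\lambda)^\vee)}.$$
These are holomorphic on the convex tubes
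$$\Omega_1=\{\operatorname{Re}s>-2e_{\min}\},\qquad\Omega_2=\{\operatorname{Re}s<1-2e_{\max}\},$$
respectively. By Lemma 4.1 and (3.1), neither family has a common zero on its tube. Put $\Omega=\Omega_1\cap\Omega_2$.

*Step 1: globalizable parameters.* Fix $w\notin S$, and take $\lambda$ and $\Pi$ as in (Q3). By Lemma 4.1 and (Z3), we can choose data at $w$ whose local integral $Z_w(s)$ is not identically zero. By (Z4) for $S\cup\{w\}$, both $Z_w$ and its dual $Z_w^\iota$ continue to nonzero meromorphic functions on $\operatorname{Re}s>0$. They have period $4\pi i/\log q_w$, as do the L-factors at $w$.

Divide the identity $\mathcal I(s)=\mathcal I^\iota(1-s)$ by the functional equation of the complete function $\mathcal L(s,\Pi)$. This gives
$$v_d(s,\lambda)=c(s)\,u_d(s,\lambda)\qquad(0<\operatorname{Re}s<1).$$
Here $c$ is independent of $d$, and is an exponential times a function of period $4\pi i/\log q_w$.

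*Step 2: the tube $\Omega$.* By density and analytic continuation,
$$u_d\,v_{d'}=u_{d'}\,v_d\tag{4.1}$$
on $\Omega$. Hence $v_d=c(s,\lambda)u_d$ on $\Omega$, with $c$ holomorphic and nowhere zero. By density again, $\partial_s\log c$ has period $4\pi i/\log q_w$ in $s$.

This holds for every $w\notin S$. Two places of different residue characteristics give incommensurable periods, so $\partial_s\log c$ is independent of $s$. Therefore
$$c(s,\lambda)=e^{\alpha(\lambda)+\beta(\lambda)s},$$
with $\alpha,\beta$ holomorphic on the projection $\Lambda=\{e_{\max}-e_{\min}<\frac12\}$ of $\Omega$.

*Step 3: all parameters.* The formula $u_d=c^{-1}v_d$ extends $u_d$ to the connected tube $\Omega_1\cup(\mathbb C\times\Lambda)$. The convex hull of this tube is $\mathbb C^{1+N}$. By Bochner's tube theorem, $u_d$ is entire. The same argument applies to $v_d$. This proves (a).

Identity (4.1) now holds everywhere. So does $\partial_s^2\log(v_d/u_d)=0$, after clearing denominators. Fix any $\lambda$. By Lemma 4.1 and linearity in $d$, some $d$ makes both $u_d(\cdot,\lambda)$ and $v_d(\cdot,\lambda)$ nonzero. Their ratio is then of the form $Ae^{Bs}$, and (4.1) gives (b). ∎

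## 5. The open orbit recurrence

Fix $s_0\in\mathbb C$ and define
$$o(\sigma)=\min_{W\in\mathcal W(\sigma),\ \xi\in X_S}\operatorname{ord}_{s=s_0}Z(s,W,\xi).$$
This integer depends only on the space $\mathcal W(\sigma)$.

**Proposition 5.1.** *Suppose that the last block $\rho$ of $\sigma$ at a place $v$ is cuspidal. Let $\sigma^t$ be obtained by replacing $\rho$ with $\rho|\det|^t$. Then there is $T$ such that $o(\sigma)\le o(\sigma^t)$ whenever $\operatorname{Re}t>T$.*

*Proof.* We expand each zeta integral of $\sigma^t$ in zeta integrals of $\sigma$.

**Reduction.** Put $F=k_v$. Fix $\xi$ and the Whittaker functions at the other places, and omit the latter from the notation. Let $V$ now denote the induced space at $v$. By (Z2) it suffices to treat $Z(s,W_{f,t},\phi\xi)$, with $f\in V$ and $\phi\in\mathcal S(F^n)$.

Let $\mathcal L'(s)$ be the product of the factors of $\mathcal L(s,\sigma)$ that do not involve $\rho$. By Theorem B(a) and (3.1),
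$$\mathcal A(s,t)=Z(s,W_{f,t},\phi\xi)/\mathcal L'(s)$$
is holomorphic for $\operatorname{Re}s>\operatorname{Re}s_0-1$ and $\operatorname{Re}t>T$. Here $T$ depends only on $\sigma$ and $s_0$.

We must show that the Taylor coefficients of $\mathcal A$ at $s_0$ of degree less than $o(\sigma)-\operatorname{ord}_{s_0}\mathcal L'$ vanish. They are holomorphic in $t$. So we may take $\operatorname{Re}t$ as large as we like, depending on the chosen vectors.

**The open orbit.** Let $\rho$ have size $m$. By induction in stages, the representation at $v$ is $\operatorname{Ind}_{\bar Q}^G(\pi'\otimes\rho|\det|^t)$, where $\bar Q$ is the lower parabolic subgroup of type $(n-m,m)$. Let $U$ be the opposite unipotent radical, and let $\ell$ be the Whittaker functional on $\pi'\otimes\rho$. For $\operatorname{Re}t$ large we have the absolutely convergent integral
$$W_{f,t}(g)=\int_U\ell(f_0(ug))\,|\det b(ug)|^t\,\psi^{-1}(u)\,du.\tag{5.1}$$
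Here $ug=\bar q\kappa$ with $\bar q\in\bar Q$ and $\kappa\in K$, and $b(ug)\in G_m(F)$ is the lower right block of $\bar q$.

For $x\in F^n$, let $\Delta(x,g)\in F^m$ consist of the last $m$ coordinates of $xg^{-1}$. The condition $\Delta\ne0$ defines the open $G$-orbit in $F^n\times(\bar Q\backslash G)$. Since $e_nu=e_n$, the equation $ug=\bar q\kappa$ gives
$$\Delta(e_ng,\kappa)=e_m\,b(ug).\tag{5.2}$$
This identity lets us absorb the factor $|\det b|^t$ into a function on the open orbit.

For a $V$-valued Schwartz function $\Phi\in\mathcal S(F^n;V)$, put $W_\Phi(g)=W_{\Phi(e_ng),0}(g)$. We claim that
$$\mathcal Z(\Phi):=\frac{Z(s,W_\Phi,\xi)}{\mathcal L(s,\sigma)}\ \text{ is entire, and }\ \operatorname{ord}_{s_0}Z(s,W_\Phi,\xi)\ge o(\sigma).\tag{5.3}$$
For $\Phi=\phi\otimes f$ this follows from (Z2) and Theorem B(a). That settles the non-archimedean case.

For archimedean $F$, the map $(\phi,f)\mapsto\mathcal Z(\phi\otimes f)\in\mathcal O(\mathbb C)$ is separately continuous by the closed graph theorem, because evaluation at $s$ is continuous for $\operatorname{Re}s$ large. So it extends continuously to $\mathcal S(F^n)\widehat\otimes V=\mathcal S(F^n;V)$. By (Q1), the extension is given by the integral for $\operatorname{Re}s$ large. This proves (5.3).

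**Non-archimedean $F$.** Realize $\rho$ in its Whittaker model. For $y\in F^m\setminus\{0\}$, consider the coset $C_y=\{h\in G_m(F):e_mh=y\}$ of $P_m$. By the Gelfand–Kazhdan theorem, restriction identifies $\rho$ with the smooth $\psi$-equivariant functions on $C_y$ that have compact support modulo $N_m$.

For $j\in\mathbb Z$, let $E_{y,j}\in\operatorname{End}(\rho)$ be multiplication by $1_{\operatorname{val}\det h=j}$ in this model. Put $E_{0,j}=0$. Then
$$E_{y,j}\,\rho(\kappa)=\rho(\kappa)\,E_{y\kappa,j}\qquad(\kappa\in G_m(\mathcal O_F)).$$
Hence, for $\omega\in\rho$, the map $y\mapsto E_{y,j}\omega$ is locally constant on $F^m\setminus\{0\}$. It has compact support there, because $\omega$ has compact support modulo $N_m$ and the centre. It follows that
$$\Phi_j(x)(\kappa)=\phi(x)\,(1\otimes E_{\Delta(x,\kappa),j})f(\kappa)$$
defines an element of $\mathcal S(F^n;V)$. By (5.2),
$$W_{\Phi_j}(g)=\phi(e_ng)\int_U\ell(f_0(ug))\,1_{\operatorname{val}\det b(ug)=j}\,\psi^{-1}(u)\,du.$$
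To justify this formula, apply (5.1) to $\Phi_j(e_ng)$ with a large parameter $t'$, and continue to $t'=0$. This is allowed because $|\det b|$ is bounded above and below on the support of the integrand.

Thus $\phi(e_ng)W_{f,t}(g)=\sum_jq^{-jt}W_{\Phi_j}(g)$. By Fubini's theorem, for $\operatorname{Re}s$ large, the Laurent coefficients of $\mathcal A(s,t)$ in $q^{-t}$ are $Z(s,W_{\Phi_j},\xi)/\mathcal L'(s)$. This identity continues to $s_0$. By (5.3), each Taylor coefficient in question has all its Laurent coefficients equal to zero, so it vanishes.

**Archimedean $F$.** Here $m=1$. Choose a radial $\eta\in C_c^\infty(F^\times)$, $\eta\ge 0$, with $\sum_{j\in\mathbb Z}\eta(2^jb)=1$. Put
$$\Phi_j(x)(\kappa)=\phi(x)\,|\Delta(x,\kappa)|^t\,\eta(2^j\Delta(x,\kappa))\,f(\kappa).$$
Then $\Phi_j\in\mathcal S(F^n;V)$. As before, (5.1) and (5.2) give
$$\sum_jW_{\Phi_j}(g)=\phi(e_ng)W_{f,t}(g).$$

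Take a disc $D$ centred at $s_0$ whose interior meets the half-plane of convergence for $\sigma$. Choose a continuous seminorm $\|\cdot\|$ that dominates both $\sup_D|\mathcal Z(\Phi)|$ and $\sup_xp(\Phi(x))$, where $p$ is the seminorm in (Q1) for a large $R$.

This seminorm involves finitely many derivatives. Hence $\|\Phi_j\|\ll2^{-j(\operatorname{Re}t-M)}$ for $j\ge0$, with $M$ independent of $t$. As $j\to-\infty$, $\|\Phi_j\|$ decays faster than any power of $2^{j}$, because $|x|\gg2^{-j}$ on the support of $\Phi_j$.

So for $\operatorname{Re}t>M$ the series $\sum_j\mathcal Z(\Phi_j)$ converges uniformly on $D$. Its sum equals $Z(s,W_{f,t},\phi\xi)/\mathcal L(s,\sigma)$ where the integrals converge, and hence throughout $D$. Now (5.3) gives the required order at $s_0$. ∎

The same proof applies to the family $\xi^\iota$.

## 6. Proofs of Theorems B(c) and A

Call a block of $\sigma$ *active* if it occurs in a factor of $\mathcal L(s,\sigma)$ or of $\mathcal L^\iota(1-s,\sigma^\vee)$ that has a pole at $s_0$.

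**Lemma 6.1.** *Let $\beta$ be a block of an unlinked datum $\sigma$. One can replace $\beta$ by inactive blocks of arbitrarily large exponent so that the resulting datum $\sigma^*$ is unlinked and $o(\sigma)\le o(\sigma^*)$.*

*Proof.* Move $\beta$ to the last position at its place. Write it as a quotient of $\rho_1\times\dots\times\rho_l$ with the $\rho_i$ cuspidal. By uniqueness of the Whittaker functional, replacing $\beta$ with $(\rho_1,\dots,\rho_l)$ does not change $\mathcal W(\sigma)$.

By Proposition 5.1, replacing $\rho_l$ with $\rho_l|\det|^t$, for $\operatorname{Re}t$ large, does not decrease $o$. For $t$ outside a countable set, the new block is inactive, and its product with each other block is irreducible. So we may move it to the first position without changing the Whittaker space. Repeat with $\rho_{l-1},\dots,\rho_1$. ∎

*Proof of Theorem B(c).* Put $D(\sigma)=o(\sigma)-\operatorname{ord}_{s_0}\mathcal L(s,\sigma)$. By (a), $D(\sigma)\ge0$. By (b), $D(\sigma)$ equals the corresponding number for $\sigma^\vee$, the family $\xi^\iota$ and the point $1-s_0$. We prove $D(\sigma)=0$ by induction on the number of active blocks.

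Suppose there are none, so that $\operatorname{ord}_{s_0}\mathcal L(s,\sigma)=0$. Apply Lemma 6.1 to each block in turn, making all exponents so large that the integrals converge at $s_0$. Lemma 4.1 then gives $o(\sigma)\le o(\sigma^*)=0$.

Otherwise choose a place that has active blocks. Among these let $\beta_+$ and $\beta_-$ have the largest and smallest exponents, $e_+$ and $e_-$. They may coincide.

*Case 1: $\operatorname{Re}s_0+e_++e_->0$.* A factor with a pole at $s_0$ involves only active blocks. So by (3.1), no factor of $\mathcal L(s,\sigma)$ involving $\beta_+$ has a pole at $s_0$. Apply Lemma 6.1 to $\beta_+$. The order of $\mathcal L$ at $s_0$ is unchanged, so $D(\sigma)\le D(\sigma^*)$. Since $\sigma^*$ has fewer active blocks, $D(\sigma^*)=0$.

*Case 2: $\operatorname{Re}s_0+e_++e_-\le0$.* Then $\operatorname{Re}(1-s_0)-e_--e_+>0$. So the argument of Case 1 applies to the block $\beta_-^\vee$ of $\sigma^\vee$, the family $\xi^\iota$ and the point $1-s_0$. ∎

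*Proof of Theorem A.* Let $\operatorname{Re}s_0\notin\{0,1\}$. In the exterior case, choose $\tau$ so that $L(\frac{s_0}2+\frac14+i\tau,\Pi)\neq0$ and $s_0$ is not one of the two points in (Z4). This excludes only a discrete set of $\tau$.

Take $S$ large. The representation $\Pi_S$ is generic, so Theorem B(c) provides $W$ and $\xi$ for which the first factor in
$$\mathcal I(s)=\frac{Z(s,W,\xi)}{\mathcal L(s,\Pi_S)}\cdot\mathcal L(s,\Pi)$$
is holomorphic and nonzero at $s_0$. By (Z4), $\mathcal I$ is holomorphic at $s_0$. Hence so is $L(s,\Pi,r\otimes\chi)$.

On the line $\operatorname{Re}s=1$ we use
$$L(s,\Pi\times\Pi\otimes\chi)=L(s,\Pi,\mathrm{Sym}^2\otimes\chi)\,L(s,\Pi,\wedge^2\otimes\chi).$$
By the theorem of Jacquet and Shalika, the left side has a pole at $1+it$ exactly when $\Pi^\vee\cong\Pi\otimes\chi|\cdot|^{it}$, and this pole is simple. By (Q4), neither factor on the right vanishes on the line. So exactly one factor has a pole at such a point, and there are no other poles on the line. The functional equation and complex conjugation give the statement on $\operatorname{Re}s=0$. ∎

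## 7. Proposition 3.1 in the exterior case

We use the Bump–Friedberg integral. Write $h=(h_o,h_e)\in H$ according to odd and even indices. Let $E$ be the span of the standard row vectors whose index is congruent to $n$ modulo 2, and let $h_E$ be the component of $h$ acting on $E$. Put $\epsilon=1$ for even $n$ and $\epsilon=0$ for odd $n$, and define
$$\eta_{\chi,\tau}(h)=\chi(\det h_e)\,|\det h_o/\det h_e|^{1/4+i\tau-\epsilon/2}.$$
Let $X_S=\bigotimes_{v\in S}\mathcal S(E_v)$. To $\Phi\in X_S$ attach
$$\xi(h)=\Phi(e_nh)\,\eta_{\chi,\tau}(h),\qquad\xi^\iota(h)=\widehat\Phi(e_nh)\,\eta_{\chi^{-1},-\tau}(h).$$

On the torus, $|\eta_{\chi,\tau}|=\delta_H\delta_n^{-1/2}\prod_{i\text{ odd}}|y_i|^{1/4}$. This gives (Z1). Property (Z2) follows from the Dixmier–Malliavin theorem, applied to $k_v^n$ acting through multiplication by characters. Property (Z3) is clear.

Extend $W$ and $\Phi$ by unramified data, and let $\varphi\in\Pi$ have Whittaker function $W$. For $\operatorname{Re}s$ large,
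$$\mathcal I(s)=\int_{[H]}\varphi(h)\sum_{0\ne x\in E(k)}\Phi(xh)\,\eta_{\chi,\tau}(h)\,|\det h|^{s/2}\,dh.$$
This is the identity of [BF] at $(s_1,s_2)=(\frac s2+\frac14+i\tau,\,s)$; see also [Ma]. The unitary character $\chi$ plays no role in the unfolding, and at an unramified place it only shifts $s_2$.

The part of the integral over $|\det h|\ge1$ is entire. On the remaining part apply Poisson summation and substitute $h\mapsto h^\iota$. We have
$$\eta_{\chi,\tau}(h^\iota)\,|\det h|^{-s/2}\,|\det h_E|=\eta_{\chi^{-1},-\tau}(h)\,|\det h|^{(1-s)/2}.$$
As in Tate's thesis, this gives the continuation and $\mathcal I(s)=\mathcal I^\iota(1-s)$.

Poles come only from the terms $\Phi(0)$ and $\widehat\Phi(0)$, integrated over the positive scalars. For a real $t_0$ depending only on $\Pi$ and $\chi$, they satisfy
$$\tfrac{ns}2+it_0\in\{0,\tfrac n2\}\quad(n\text{ even}),\qquad\tfrac{ns}2+\tfrac14+i\tau+it_0\in\{0,\tfrac{n+1}2\}\quad(n\text{ odd}).$$
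This proves (Z4). ∎

## 8. Proposition 3.1 in the symmetric case

### 8.1. Exceptional representations

Let $\widetilde G_{n+1}(\mathbb A)$ be the untwisted Kazhdan–Patterson double cover. By block compatibility [T1, §1], the preimage of $G_n(\mathbb A)$ is $\widetilde G_n(\mathbb A)$. Rational points and unipotent subgroups are lifted as usual. Let $d_i(a)$ be the square of either lift of $\mathrm{diag}(1,\dots,a,\dots,1)$, with $a$ in position $i$.

For $m\in\{n,n+1\}$ put $l=\lfloor m/2\rfloor$. Put $\chi_m=\chi$ for even $m$ and $\chi_m=1$ for odd $m$.

By [KP] for odd $m$, and by [T1, §2] for even $m$, there is an irreducible genuine representation $\Theta_m$ of $\widetilde G_m(\mathbb A)$ on smooth automorphic forms with the following property. At almost every finite place $v$, which we call *good*, $\Theta_{m,v}$ is the unramified exceptional representation twisted by $\chi_{m,v}^{1/2}\circ\det$. We take all good places to be odd.

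We need local facts only at good places. There $\Theta_{m,v}$ is a constituent of a principal series and has a line of $K_v$-fixed vectors. Write $J_P$ for its unnormalized Jacquet modules. By [KP, Theorems I.2.9 and I.3.5] and [Ka, §5]:

**(E1)** $J_{B_m}$ is irreducible of dimension $4^l$, and $d_i(a)$ acts on it by $\chi_m(a)\delta_m^{1/4}(d_i(a))$.

**(E2)** $\Theta_{m,v}$ has no nonzero functional that is equivariant for a character of $N_m$ nontrivial on two adjacent simple root groups.

These have two consequences. For a standard parabolic subgroup $P$ with Levi subgroup $M$, the module $J_P$ embeds in the representation of $\widetilde M$ induced from $J_{B_m}$. This is because every constituent of a principal series has a nonzero Jacquet module along the Borel subgroup. If $\mathsf J$ is the index set of a diagonal block of $M$, then $d_{\mathsf J}(a)=\prod_{i\in\mathsf J}d_i(a)$ is central in $\widetilde M$. Hence:

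**(E3)** $d_{\mathsf J}(a)$ acts on $J_P$ by $\chi_m(a)^{|\mathsf J|}\delta_m^{1/4}(d_{\mathsf J}(a))$.

Suppose now that $M$ has $l$ diagonal blocks of size 2. By (E1), the torus of each $\widetilde{\mathrm{SL}}_2\subset\widetilde M$ acts on $J_{B_m}$ through characters of the form $|b|^{1/2}$ times a Weil factor. The corresponding principal series has an even Weil representation as submodule, and its quotient has a different exponent. So $J_P$ is a direct sum of tensor products of even Weil representations. There are $4^l$ such products. Each has a one-dimensional Jacquet module, and $T_m$ permutes them transitively. Counting dimensions gives:

**(E4)** As a representation of $\widetilde{\mathrm{SL}}_2(k_v)^l$, the module $J_P$ is the sum of all tensor products of even Weil representations, each occurring once.

Composing the covering map with $\iota$ gives a second cover, on which the same functions form a representation $\Theta_m^\iota$. Conjugation by the long Weyl element shows that $\Theta_m^\iota$ satisfies (E1)–(E4) with $\chi^{-1}$ in place of $\chi$. So everything below applies to it as well.

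### 8.2. Fourier coefficients

Put $\psi_m^*(u)=\psi(u_{m-1,m}+u_{m-3,m-2}+\cdots)$. This character is nontrivial on $U_j$ exactly when $j\equiv m \pmod 2$. For $\theta\in\Theta_m$ define
$$\theta^{(m+1)}=\theta,\qquad\theta^{(j)}(g)=\int_{[U_m\cdots U_j]}\theta(ug)\,\psi_m^*(u)\,du,\qquad Q_\theta=\theta^{(2)}.$$
Thus $Q_\theta$ is a Whittaker coefficient of the constant term $\theta_{P_0}$, where $P_0$ has type $(2,\dots,2)$ or $(1,2,\dots,2)$.

**Lemma 8.1.**

*(a) If $j\equiv m\pmod2$ and $2\le j\le m$, then $\theta^{(j)}$ is left invariant under $U_{j-1}(\mathbb A)$.*

*(b) If $\theta\ne0$, then $Q_\theta\ne0$.*

*(c) For all $a\in\mathbb A^\times$, left translation by $d_{\mathsf J}(a)$ multiplies the constant term $\theta_P$ by the scalar in (E3).*

*Proof.* (a) The function $\theta^{(j)}$ is left $P_{j-1}(k)$-invariant. If the claim fails, its coefficient along $U_{j-1}$ for the standard nontrivial character is nonzero. Expand successively along $U_{j-2},\dots,U_2$. At each step the trivial or the standard character gives a nonzero coefficient. The final coefficient contradicts (E2).

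(b) Suppose that $j\equiv m\pmod 2$, $j\ge2$, $\theta^{(j+1)}\ne0$ and $\theta^{(j)}=0$. Then $\theta^{(j+1)}$ is left invariant under both $G_j(k)$ and $U_j(\mathbb A)$. The group these generate contains the kernel of the covering, since the cover of $\mathrm{SL}_j(k_v)$ does not split at a good place. This contradicts genuineness. Now use (a) and descending induction on $j$.

(c) The claim holds for $a\in k_v^\times$ at good $v$ by (E3), and for $a\in k^\times$ by automorphy. These elements generate a dense subgroup of $\mathbb A^\times$. ∎

Take $S$ so large that all $v\notin S$ are good and unramified for $\psi$ and $\chi$. Require also that each $\Theta_m$ and each $\Theta_m^\iota$ has a $K^S$-fixed vector with $Q_\theta(1)\ne0$. Put $X_S=\Theta_n^{K^S}\otimes\Theta_{n+1}^{K^S}$, and attach to $\theta\otimes\theta'$ the function
$$\xi(g)=Q_\theta(g)\,Q_{\theta'}(g)\,|\det g|^{-1/4}.$$
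A product of two genuine functions descends to $G(k_S)$. Since $\psi_n^*\psi_{n+1}^*=\psi$ on $N_n$, this function is $\psi^{-1}$-equivariant. Define $\xi^\iota$ in the same way using the second cover.

Right translation of $\theta'$ by $u\in U_{n+1}(k_v)\cong k_v^n$ multiplies $\xi(g)$ by $\psi^{-1}(e_ng_vu)$. Integrating against Schwartz functions, and using the Dixmier–Malliavin theorem, gives (Z2).

By (E4), the $(N_m,(\psi_m^*)^{-1})$-equivariant functional on $\Theta_{m,w}$ is unique up to a scalar for $w\notin S$. It is nonzero on the spherical vector, by the choice of $S$. This gives (Z3).

### 8.3. The estimate (Z1)

We claim that
$$|Q_\theta(a\kappa)|\ll\delta_m^{1/4}(a)\qquad(a\in T_m(k_S),\ \kappa\in K_S).\tag{8.1}$$

Restrict $\theta_{P_0}$ to $\widetilde{\mathrm{SL}}_2(\mathbb A)^l$. The result is a smooth automorphic form. By Lemma 8.1(c), its constant terms have exponent $|b|^{1/2}$ along each torus $\mathrm{diag}(b,b^{-1})$. By Langlands' criterion, it and all its derivatives are square-integrable. So it is a smooth vector in a finite sum of discrete automorphic representations.

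By (E4), these representations have even Weil components at a good place. By Waldspurger's classification [W], a discrete representation of $\widetilde{\mathrm{SL}}_2(\mathbb A)$ with such a component consists of one-variable theta series. Hence, on $\widetilde{\mathrm{SL}}_2(\mathbb A)^l$, the function $Q_\theta$ is a finite sum of functions $h\mapsto(\omega(h)\Phi)(x)$, where $\omega$ is a Weil representation and $\Phi\in\mathcal S(\mathbb A^l)$. On the torus these are $O(\prod_j|b_j|^{1/2})=O(\delta_m^{1/4})$.

This torus and the elements $d_{\mathsf J}(a)$ generate a subgroup of finite index in $T_m(k_S)$. Applying Lemma 8.1(c) and the preceding bound to finitely many translates of $\theta$ proves (8.1) for $\kappa=1$. The uniform boundedness principle, on the Fréchet space of vectors of a fixed level, makes the bound uniform in $\kappa$.

On $T_n$ we have $\delta_{n+1}=\delta_n|\det|$. So (8.1) gives $|\xi(a\kappa)|\ll\delta_n^{1/2}(a)$. The rapid decay in each $y_{n,v}$ then follows from (Z2). This proves (Z1).

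### 8.4. The unramified computation

Let $v\notin S$, with uniformizer $\varpi$. Let $x\in\Theta_{m,v}$ be spherical, and let $\ell$ be the equivariant functional of §8.2.

By (E4), $\ell$ factors through a single product of even Weil representations. Realize this product on functions $\Phi$ on $k_v^l$ that are even in each variable, so that $\ell(\Phi)=\Phi(1,\dots,1)$. The image of $x$ is a multiple of the characteristic function of $\mathcal O_v^l$.

Let $t$ be a lift of $\varpi^\mu=\mathrm{diag}(\varpi^{\mu_1},\dots,\varpi^{\mu_m})$.

Suppose first that $\mu_i-\mu_{i+1}$ is odd for some diagonal block $\{i,i+1\}$ of $P_0$. Then $\ell(tx)=0$. Indeed, the Weil representation of an unramified additive character has no nonzero vector fixed by $t\,\mathrm{SL}_2(\mathcal O_v)t^{-1}$, as one sees from the supports of $\Phi$ and its Fourier transform.

Suppose next that $\mu$ is dominant with all parts even, and take $t=\prod_id_i(\varpi^{\mu_i/2})$. By Schur's lemma, $t$ acts by $\Phi(z)\mapsto c\,\Phi(bz)$, where the entries of $b$ are the numbers $\varpi^{(\mu_i-\mu_{i+1})/2}$. Evaluation at $0$ factors through $J_{B_m}$, so (E1) determines $c$. We obtain
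$$\ell(tx)=\chi_m(\varpi)^{|\mu|/2}\,\delta_m^{1/4}(\varpi^\mu)\,\ell(x).$$

Apply this to $m=n$, and to $m=n+1$ with $\mu_{n+1}=0$. The two parity conditions together force every $\mu_i$ to be even.

Let $\alpha=(\alpha_i)$ be the Satake parameter of $\Pi_v$. Shintani's formula gives $W_v(\varpi^\mu)=\delta_n^{1/2}(\varpi^\mu)s_\mu(\alpha)$, where $s_\mu$ is the Schur polynomial. By Littlewood's identity [Mac, I.5], the local integral equals
$$\sum_{\substack{\mu_1\ge\dots\ge\mu_n\ge0\\ \text{all }\mu_i\text{ even}}}s_\mu(\alpha)\big(\chi(\varpi)q_v^{-s}\big)^{|\mu|/2}=\prod_{i\le j}\big(1-\alpha_i\alpha_j\chi(\varpi)q_v^{-s}\big)^{-1}.\tag{8.2}$$

### 8.5. The global integral

Let $\theta'_+$ and $\theta'_-$ be the constant terms of $\theta'$ along $U_{n+1}$ and along its transpose. For $\varphi\in\Pi$, write $\langle F\rangle_{\mathcal D}$ for the integral of $\varphi\,\theta\,F\,|\det|^{s/2-1/4}$ over a subset $\mathcal D\subset[G]$. We show that $\mathcal I(s)=\langle\theta'-\theta'_+\rangle_{[G]}$.

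**Convergence.** Fourier expansion gives
$$(\theta'-\theta'_+)(g)=\sum_{\gamma\in P_n(k)\backslash G(k)}\theta'^{(n+1)}(\gamma g).$$
By uniform moderate growth, the term indexed by $\gamma$ is bounded by a fixed power of $\|g\|$ times a rapidly decreasing function of $e_n\gamma g\in\mathbb A^n$.

Write $g=zg_1$, with $z$ a positive scalar and $|\det g_1|=1$. The sum decays rapidly as $z\to\infty$ and grows at most polynomially as $z\to0$, with polynomial dependence on $\|g_1\|$. Since $\varphi$ decays rapidly in $g_1$, the integral converges for $\operatorname{Re}s$ large, and its part over $|\det|\ge1$ is entire. By symmetry, $\langle\theta'-\theta'_-\rangle_{|\det|\le1}$ is entire.

**Unfolding.** Unfold the sum, and insert $\varphi(g)=\sum_{N_n(k)\backslash P_n(k)}W(\gamma g)$. The usual gauge estimate for $W$ justifies this for $\operatorname{Re}s$ large. The result is
$$\int_{N_n(\mathbb A)\backslash G(\mathbb A)}W(g)\,|\det g|^{s/2-1/4}\int_{[N_n]}\theta^{(n+1)}(ug)\,\theta'^{(n+1)}(ug)\,\psi(u)\,du\,dg.$$

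In the inner integral, integrate over $[U_n],[U_{n-1}],\dots,[U_2]$ in turn. By Lemma 8.1(a), one of $\theta^{(j+1)}$ and $\theta'^{(j+1)}$ is left $U_j(\mathbb A)$-invariant. So integration over $[U_j]$ turns $\theta^{(j+1)}\theta'^{(j+1)}$ into $\theta^{(j)}\theta'^{(j)}$. The inner integral is therefore $Q_\theta(g)Q_{\theta'}(g)$. By (8.2), the whole integral is $Z(s,W,\xi)\mathcal L^S(s,\Pi)=\mathcal I(s)$.

The same computation for the second cover, followed by the substitution $g\mapsto g^\iota$, gives $\mathcal I^\iota(1-s)=\langle\theta'-\theta'_-\rangle_{[G]}$ for $\operatorname{Re}s$ very negative.

**Poles and functional equation.** Consider the entire function
$$\mathcal E(s)=\langle\theta'-\theta'_+\rangle_{|\det|\ge1}+\langle\theta'-\theta'_-\rangle_{|\det|\le1}.$$
In the respective half-planes,
$$\mathcal I(s)=\mathcal E(s)+\langle\theta'_--\theta'_+\rangle_{|\det|\le1},\qquad \mathcal I^\iota(1-s)=\mathcal E(s)-\langle\theta'_--\theta'_+\rangle_{|\det|\ge1}.$$

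By Lemma 8.1(c) for the two covers, a positive scalar $z$ multiplies $\varphi\,\theta\,\theta'_\pm$ by $|\det z|^{\pm1/4}$ times a unitary character. Integrating over $z$, we find that both expressions equal
$$\mathcal E(s)+\frac{C_-}{s-1+it_-}-\frac{C_+}{s+it_+},$$
with constants $C_\pm$ and real numbers $t_\pm$. This proves (Z4), and completes the proofs of Proposition 3.1 and of Theorems A and B. ∎
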